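\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}

\newtheorem{teo}{Theorem}[section]
\newtheorem{Prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{corollario}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{Defi}[teo]{Definition}
\newtheorem{oss}[teo]{Remark}
\newtheorem{no}[teo]{Notation}
\newtheorem*{problem}{Problem}

\newcommand{\R}{\mathbb R}
\newcommand{\He}{\mathbb H}
\newcommand{\G}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\E}{\mathcal E}
\newcommand{\nH}{\nabla_{\!H}}
\newcommand{\dH}{\operatorname{div}_{H}}
\newcommand{\lr}[1]{\langle #1\rangle}
\newcommand{\step}[2]{\smallskip\noindent{\bf Step #1.}\,[#2]\,\,}

\begin{document}

\begin{center}
{\bf\LARGE De Giorgi's conjecture fails\\[3pt] in the first Heisenberg group}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
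\end{center}
\markboth{De Giorgi's conjecture in the Heisenberg group}{De Giorgi's conjecture in the Heisenberg group}

\section*{Abstract}
{\small We construct entire solutions of the Allen--Cahn equation in the sub-Riemannian Heisenberg group $\He^1$ which are strictly monotone in a horizontal direction, minimize the energy, and are not one-dimensional. Their level sets are smooth entire intrinsic graphs of arbitrarily small slope. We also prove that equally flat solutions in $\He^n$, $n\ge2$, are one-dimensional. The main tool is the Jacobi field given by the vertical derivative.

\noindent{\scriptsize\sc Key words and phrases:} {\scriptsize\sf Heisenberg groups; Allen--Cahn equation; De Giorgi's conjecture; Jacobi fields; stability; Grushin operator.}

\noindent{\scriptsize\sc Mathematics Subject Classification:} {\scriptsize 35J61, 35R03, 35B08, 53C17.}}

\tableofcontents

\section{Introduction}

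The Allen--Cahn equation $\Delta u+u-u^3=0$ describes a transition between the two pure phases $u=\pm1$. Its simplest non-constant solution is the profile
$$g(s):=\tanh\big(s/\sqrt2\big),$$
composed with an affine function of unit gradient. In 1978 De Giorgi \cite{DG} conjectured that, in $\R^N$ with $N\le8$, every bounded entire solution which is strictly monotone in one direction is of this form. The restriction on $N$ comes from the Bernstein problem: at large scales the level sets of such a solution should resemble entire minimal graphs.

The conjecture was proved by Ghoussoub and Gui \cite{GG} for $N=2$ and by Ambrosio and Cabr\'e \cite{AC} for $N=3$. Savin \cite{Sa} proved it for $N\le 8$ when $u$ tends to $\pm1$ in the direction of monotonicity, and del Pino, Kowalczyk and Wei \cite{DKW} found counterexamples for $N\ge9$. If the limits are uniform, or if the level sets are uniformly Lipschitz graphs, one-dimensional symmetry holds in all dimensions; see \cite{BBG,BHM,Fa}.

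In this paper we consider the same question in the Heisenberg groups $\He^n$, where the Laplacian is replaced by the sub-Laplacian $\Delta_H=\sum_j(X_j^2+Y_j^2)$:
\begin{equation}\label{AC}
\Delta_Hu+u-u^3=0 .
\end{equation}
The large scale limit of the corresponding energy is the $H$-perimeter; see \cite{MSC}. The level sets of a function which is monotone along $X_1$ are intrinsic graphs, so the counterpart of De Giorgi's question reads as follows.

\begin{problem}
Let $u:\He^n\to(-1,1)$ solve \eqref{AC} and satisfy $X_1u>0$. Is $u$ one-dimensional?
\end{problem}

Birindelli and Prajapat \cite{BP} proved one-dimensional symmetry when $u$ tends to $\pm1$ \emph{uniformly} in a horizontal direction. Birindelli and Lanconelli \cite{BL} showed that monotonicity along the \emph{vertical} field $T$ does not imply it. Their example is cylindrically symmetric, so its horizontal gradient vanishes on the vertical axis. Birindelli and Valdinoci \cite{BV} obtained a vertically monotone example in the Grushin plane. Geometric inequalities for stable solutions, and the role of right invariant vector fields, were studied in \cite{FV,BFV}. For $n\ge5$ the Problem has a negative answer for a Euclidean reason, since the solution of \cite{DKW} lifts to a $T$-invariant one.

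The case where a positive answer is most to be expected is $n=1$. Indeed, stable entire intrinsic minimal graphs of class $C^2$ in $\He^1$ are vertical planes \cite{BSV,DGNP}, whereas Giovannardi and Verzellesi \cite{GV} have recently shown that this Bernstein property fails in every $\He^n$ with $n\ge2$. To our knowledge the Problem has remained open for $n=1$. We shall answer it in the negative, even for minimizers.

Our starting point is an idea of Montefalcone \cite{M}. On an $H$-minimal hypersurface, the vertical component of the normal (divided by the length of the horizontal one) solves the Jacobi equation. When this function has a sign, the logarithmic argument of Fischer-Colbrie and Schoen \cite{FCS} yields stability. For equation \eqref{AC} the same role is played by $w=Tu$. The horizontal derivative $X_1u$ does \emph{not} solve the Jacobi equation, and no maximum principle is available for it. We therefore construct solutions with $w>0$, estimate $w$ by exploiting its sign, and deduce horizontal monotonicity only at the end. The shape of the solutions is suggested by the perimeter minimizing graphs $x=c\operatorname{sgn}(t)\sqrt{|t|}$ of Monti, Serra Cassano and Vittone \cite{MSV}, which escape the Bernstein theorem because they are not of class $C^1$ as graphs.

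The paper is arranged as follows. Sections \ref{s:heis} and \ref{s:sol} contain notation and definitions.

In Section \ref{s:jac} we write down the equations for $Tu$ and $X_1u$, and the energy formula associated with a positive Jacobi field.

Section \ref{s:tech} collects some tools for the Grushin operator, to which $\Delta_H$ reduces on functions of two variables.

In Section \ref{s:strip} we solve a Dirichlet problem on long strips and compute the 1st and 2nd variation, in the vertical direction, of a weighted $L^2$ norm of $w$. These formulae show that, if this norm is small, then it is almost the same on all slices. Hence a non-trivial entire solution survives in the limit.

In Section \ref{s:mono} we compare $w$ with $1-u^2$. This is the delicate point, since both functions are exponentially small away from the interface and monotonicity has to hold there as well.

In Section \ref{s:sym} we obtain our main result. In $\He^1$ we write $X,Y$ for $X_1,Y_1$.

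\begin{teo}\label{main}
For every $\varepsilon\in(0,1)$ there is a smooth solution $u=g(\phi)$ of \eqref{AC} in $\He^1$ with the following properties:
\begin{itemize}
\item[(i)] $|\nH\phi-X|\le\varepsilon$; in particular $Xu>0$, and $u$ tends to $\pm1$ at the two ends of every integral line of $X$;
\item[(ii)] $Tu>0$, and $u$ is a minimizer of the energy, hence stable;
\item[(iii)] $\{u=0\}=\{x=-a(t)\}$, where $a$ is smooth, odd, increasing, and $|a(t)|/\sqrt{|t|}$ stays between two positive constants as $|t|\to\infty$.
\end{itemize}
No level set of $u$ is a plane. In particular, $u$ is not one-dimensional.
\end{teo}

\begin{corollario}
De Giorgi's conjecture is false in $\He^1$, even for minimizers with limits $\pm1$ whose level sets are smooth entire intrinsic graphs of arbitrarily small slope.
\end{corollario}

In the same section we show that property (i) singles out the first Heisenberg group.

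\begin{teo}\label{rigid}
Let $n\ge2$ and let $u=g(\phi)$ solve \eqref{AC} in $\He^n$. If $|\nH\phi-X_1|\le\frac1{10}$, then $u$ is one-dimensional.
\end{teo}

Without a flatness assumption, we do not settle the Problem for $n=2,3,4$. Counterexamples in other Carnot groups are given in Section \ref{s:ex}.

\subsection{Heisenberg groups}\label{s:heis}
We identify $\He^n$ with $\R^n\times\R^n\times\R$, endowed with the law
$$(x,y,t)\bullet(x',y',t')=(x+x',\,y+y',\,t+t'+x\cdot y').$$
The exponential coordinates of this point are $(x,y,t-x\cdot y/2)$. The left invariant fields
$$X_j=\partial_{x_j},\qquad Y_j=\partial_{y_j}+x_j\partial_t,\qquad T=\partial_t$$
satisfy $[X_j,Y_j]=T$, and the other brackets vanish. We declare the $X_j,Y_j$ orthonormal and denote by $\nH$ and $\dH$ the horizontal gradient and divergence. Integrals are taken with respect to Lebesgue measure.

We use the following known facts about the sub-Laplacian of a Carnot group, in the cases $\He^n$ and $\He^1\times\R$. Here $B(p)$ is the unit Carnot--Carath\'eodory ball centered at $p$.

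\begin{Prop}\label{known}
There is a constant $C$, depending only on the group, such that for every $C^2$ function $f$ on the group and every point $p$:
\begin{itemize}
\item[(i)] $|\nH f(p)|\le C\sup_{B(p)}\big(|f|+|\Delta_Hf|\big)$;
\item[(ii)] if $f\ge0$ and $|\Delta_Hf|\le2f$, then $\sup_{B(p)}f\le Cf(p)$.
\end{itemize}
Moreover, bounded distributional solutions of \eqref{AC} are smooth.
\end{Prop}

Item (i) and the last assertion follow from the fundamental solution and the regularity theory of Folland \cite{Fo}. Item (ii) is the Harnack inequality for a bounded potential; see \cite{CGL}. The constants do not depend on $p$ by left invariance.

\subsection{Solutions, level sets and energy}\label{s:sol}
Equation \eqref{AC} is the Euler--Lagrange equation of
$$\E(u;\Omega):=\int_\Omega e(u),\qquad e(u):=\tfrac12|\nH u|^2+\tfrac14(1-u^2)^2 .$$

\begin{Defi}
A solution $u$ is a \emph{minimizer} if $\E(u;\Omega)\le\E(f;\Omega)$ for every bounded open set $\Omega$ and every locally Lipschitz $f$ which agrees with $u$ outside a compact subset of $\Omega$. It is \emph{stable} if the 2nd variation of $\E$ at $u$ is non-negative on compactly supported functions. It is \emph{one-dimensional} if its level sets are parallel hyperplanes in exponential coordinates.
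\end{Defi}

\begin{oss}\label{planes}
A point of a level set is \emph{characteristic} if $\nH u=0$ there. A hyperplane of $\He^n$ is either vertical, that is, tangent to $T$, or it has a characteristic point. Hence a function with $X_1u>0$ and $Tu>0$ has no level set which is a hyperplane.

In $\He^1$, the \emph{intrinsic graph} of $\gamma:\R^2\to\R$ is the set of points $(0,y,t)\bullet(\gamma,0,0)=(\gamma(y,t),y,t)$, and its \emph{slope} is $|\gamma_y+\gamma\gamma_t|$. For a level set of $u$ the slope equals $|Yu/Xu|$. So the level sets in Theorem \ref{main} are entire intrinsic graphs of slope at most $\varepsilon/(1-\varepsilon)$.
\end{oss}

\section{Jacobi fields and divergence formulae}\label{s:jac}

Let $u:\He^n\to(-1,1)$ solve \eqref{AC}, and let $\LL:=\Delta_H+1-3u^2$ be its Jacobi operator.

\begin{lemma}\label{jac}
Set $w:=Tu$ and $v:=X_1u$. Then $\LL w=0$ and $\LL v=-2Y_1w$. If $v>0$, the function $\varpi:=w/v$ satisfies
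\begin{equation}\label{burg}
\dH\big(v^2(\nH\varpi-\varpi^2Y_1)\big)=0 .
\end{equation}
\end{lemma}

\begin{proof}
The field $T$ commutes with $\Delta_H$, while $X_1\Delta_H=\Delta_HX_1+2Y_1T$. This gives the first two identities. Therefore $\dH(v^2\nH\varpi)=v\LL w-w\LL v=Y_1(w^2)$, which is \eqref{burg}.
\end{proof}

The next statement is the analogue of the stability criterion of \cite{M}, in the finite form given by the calibration of Alberti, Ambrosio and Cabr\'e \cite{AAC}.

\begin{Prop}\label{minim}
If $Tu>0$ and $u(x,y,t)\to\pm1$ as $t\to\pm\infty$ for all $(x,y)$, then $u$ is a minimizer.
\end{Prop}

\begin{proof}
Let $f=u$ outside a compact set $K\subset\Omega$. Truncating $f$ at $\pm1$ does not increase the energy. Truncating further, on $K$, at levels $\pm\lambda$ with $\lambda\uparrow1$, we see that we may assume $|f|<1$. For $p=(x,y,t)$ set $U(p,s):=u(x,y,t+s)$. Then $f(p)=U(p,s(p))$ for a Lipschitz function $s$ supported in $K$. Put
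$$V(p):=\int_0^{s(p)}\partial_\sigma U\,\nH U(p,\sigma)\,d\sigma ,$$
where $\nH U$ is taken for fixed $\sigma$. Since each $U(\cdot,\sigma)$ solves \eqref{AC}, we have
$$\dH V=\partial_sU\,\nH U\cdot\nH s+\big[e(U(\cdot,\sigma))\big]_{\sigma=0}^{\sigma=s(p)} .$$
As $\nH f=\nH U+\partial_sU\,\nH s$, this says that $e(f)=e(u)+\dH V+\frac12(\partial_sU)^2|\nH s|^2$. It remains to integrate over $\Omega$.
\end{proof}

\section{Some technical preliminaries about the Grushin operator}\label{s:tech}

From here to the end of Section \ref{s:mono} we work with functions of $(x,t)\in\R^2$, regarded as functions on $\He^1$ which do not depend on $y$. On such functions $X=\partial_x$, $Y=x\partial_t$, and $\Delta_H$ is the Grushin operator $\partial_x^2+x^2\partial_t^2$.

\begin{no}
For $\mu\in[0,1]$ we set
$$m:=\sqrt{x^2+\mu},\qquad \G_\mu:=\partial_x^2+m^2\partial_t^2,\qquad\nabla f:=(f_x,mf_t).$$
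We write $\lr x:=1+|x|$, so that $m\le\lr x$ and $\lr{x+x'}\le\lr x\lr{x'}$. Given a function $u$, we put
$$w:=u_t,\qquad \xi:=u_x-\frac{1-u^2}{\sqrt2}.$$
Note that $\xi=0$ for $u=g(x+\mathrm{const})$. In Sections \ref{s:tech}--\ref{s:mono} the letters $C,c$ denote positive \emph{absolute} constants, unless otherwise stated.
\end{no}

\begin{lemma}\label{harn}
There is an absolute constant $C_0$ with the following property. If $f\in C^2(\R^2)$ is non-negative and $|\G_\mu f|\le2f$ for some $\mu\in[0,1]$, then $|\nabla f|\le C_0f$.
\end{lemma}

\begin{proof}
On $\He^1\times\R$ consider $\tilde f(x,y,t,s):=f(x,t+\sqrt\mu\,s)$. Then $(X^2+Y^2+\partial_s^2)\tilde f=\G_\mu f$, and the horizontal gradient of $\tilde f$ has length $|\nabla f|$. Now apply (i) and (ii) of Proposition \ref{known}.
\end{proof}

\begin{lemma}\label{decay}
Let $P_0=(x_0,t_0)$, let $r,\rho,M>0$, and let $f\le M$ be continuous on the box
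$$Q(P_0;r,\rho):=\{|x-x_0|\le r,\ |t-t_0|\le r\rho\}.$$
Suppose that, at the interior points where $f>0$, the function $f$ is of class $C^2$, $m\le\rho$, and $\G_\mu f\ge f$. Then $f(P_0)\le4Me^{-r}$.
\end{lemma}

\begin{proof}
Set $\Theta:=\frac M{\cosh r}\big(\cosh(x-x_0)+\cosh\frac{t-t_0}\rho\big)$. Then $f\le\Theta$ on the boundary, and $\G_\mu\Theta\le\Theta$ where $m\le\rho$. At a positive interior maximum of $f-\Theta$ we would have $0\ge\G_\mu(f-\Theta)\ge f-\Theta>0$. Hence $f(P_0)\le\Theta(P_0)$.
\end{proof}

\begin{lemma}\label{front}
Let $I\subset\R$ be an interval and let $u\in C^1(\R\times I)$ be such that $u(\cdot,t)$ has a zero for every $t\in I$. Suppose that
$$|\xi|\le\eta,\qquad 0\le\lr x\,w\le\eta,$$
with $\eta$ smaller than an absolute constant. Then $u(\cdot,t)$ has a unique zero $-a(t)$. Setting $z:=x+a(t)$, we have:
\begin{itemize}
\item[(i)] $u$ has the sign of $z$, and at the points where $|u|\le\frac9{10}$ one has $\frac1{10}\le u_x\le1$ and $|z|\le9$;
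\item[(ii)] $a'=w/u_x$ at $(-a(t),t)$, and $0\le\lr a\,a'\le10\eta$;
\item[(iii)] if $R:=|z(P_0)|>0$ and $|t-t_0|\le16R(R+|x_0|)$, then
$$|a(t)-a(t_0)|\le C\sqrt\eta\,R\le R/8 .$$
\end{itemize}
\end{lemma}

\begin{proof}
Where $|u|\le\frac9{10}$ we have $0.13\le(1-u^2)/\sqrt2\le0.71$, which gives the bounds on $u_x$. So $u(\cdot,t)$ crosses the interval $[-\frac9{10},\frac9{10}]$ only once, and (i) follows. Item (ii) follows from the implicit function theorem.

To prove (iii), set $a_0:=a(t_0)$ and $|a(t)-a_0|=:\vartheta R$. The mean value of $|s|$ on the interval with endpoints $a_0,a(t)$ is at least $\frac14(|a_0|+|a(t)|)\ge\frac18(\vartheta R+|a_0|)$. Integrating (ii) and using $|x_0|\le R+|a_0|$, we get
$$\vartheta R\,(\vartheta R+|a_0|)\le C\eta|t-t_0|\le C\eta R\,(R+|a_0|).$$
Thus $\min\{\vartheta^2,\vartheta\}\le C\eta$.
\end{proof}

\section{Variational formulae on a strip}\label{s:strip}

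Let $\ell\ge1$, $\mu:=1/\ell$ and $A\ge0$. On the strip $S:=\R\times[-\ell,\ell]$ we consider the problem
\begin{equation}\label{dir}
\G_\mu u+u-u^3=0,\qquad u(x,\pm\ell)=g(x\pm A),\qquad g(x-A)\le u\le g(x+A).
\end{equation}
Since $\mu>0$, the equation is elliptic. We set
$$k(t):=\int_\R m^2w^2\,dx .$$

\begin{lemma}\label{exist}
Problem \eqref{dir} has a unique solution. It is smooth on $S$, its derivatives of all positive orders are $O(e^{-|x|})$, and
$$w\ge0,\qquad u(-x,-t)=-u(x,t).$$
Moreover, for every $\delta>0$ there is $A>0$ such that $\max k=\delta^2$.
\end{lemma}

\begin{proof}
The functions $g(x\pm A)$ are ordered solutions of the equation. The method of sub- and supersolutions on the rectangles $[-R,R]\times[-\ell,\ell]$, with boundary values $g(x+At/\ell)$, gives a solution of \eqref{dir} as $R\to\infty$.

For any solution, $u-g(x+A)$ is $O(e^{-\sqrt2|x|})$, and so are all the derivatives of its boundary values. On $\{|x-x_0|\le1/\lr{x_0}\}$ the equation becomes uniformly elliptic after dilating $x$ by the factor $\lr{x_0}$. So the Schauder estimates up to the boundary give the decay of the derivatives. These bounds depend on $\ell$ and are uniform for bounded $A$.

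Uniqueness is obtained by the sliding method of \cite{BN}. We may assume $A>0$. Let $u,\tilde u$ be two solutions. By the strong maximum principle, they lie strictly between $g(x-A)$ and $g(x+A)$ in the interior of $S$. We claim that, for all $h\in(0,2\ell]$,
\begin{equation}\label{slide}
u(x,t)\le\tilde u(x,t+h)\qquad\text{for }-\ell\le t\le\ell-h .
\end{equation}
The inequality is always strict for $t=-\ell$ and for $t=\ell-h$. It holds for $h=2\ell$, and the set of $h$ for which it holds is closed in $(0,2\ell]$. If it holds for $h_0$, it is strict by the strong maximum principle. Fix $R$ with $g(R-A)\ge\frac34$. For $h$ near $h_0$, inequality \eqref{slide} holds on $\{|x|\le R\}$ by compactness. On $\{|x|\ge R\}$ the difference of its two sides tends to zero at infinity, and it cannot have a positive maximum because $s-s^3$ is strictly decreasing on each of the intervals $\pm s\ge\frac34$. So the set is also open, and the claim follows. Letting $h\to0$ gives uniqueness, and hence the symmetry. Taking $\tilde u=u$ gives $w\ge0$.

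By uniqueness and the uniform bounds, $\max k$ is a continuous function of $A$. It vanishes for $A=0$. It is unbounded, because
$$\int_\R m^2\big(g(x+A)-g(x-A)\big)^2dx\le4\ell^2\max k .\qedhere$$
\end{proof}

\begin{oss}[Reflection of the Jacobi field]\label{refl}
We have $\G_\mu w=(3u^2-1)w$. On the lines $t=\pm\ell$ the equation in \eqref{dir} gives $w_t=u_{tt}=0$. Hence, extending $u$ and $w$ to $\R^2$ by repeated \emph{even} reflection in these lines, we obtain a non-negative function $w\in C^2(\R^2)$ which still satisfies $\G_\mu w=(3u^2-1)w$. By Lemma \ref{harn},
\begin{equation}\label{dw}
|w_x|\le C_0w,\qquad m|w_t|\le C_0w\qquad\text{on all of }S.
\end{equation}
\end{oss}

Formula \eqref{first} below is a Hamiltonian identity in the sense of \cite{Gui}.

\begin{lemma}[1st and 2nd variation of $k$]\label{var}
The solution of \eqref{dir} satisfies
\begin{align}
\xi_x-\sqrt2\,u\,\xi&=-m^2w_t,\label{ode}\\
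k(t)&=k(\ell)+\int_\R\xi^2\,dx,\label{first}\\
\tfrac12k''(t)&\ge\int_\R m^2w_t^2\,dx+\sqrt2\int_\R\xi\,w^2\,dx .\label{second}
\end{align}
\end{lemma}

\begin{proof}
We have $\xi_x=u_{xx}+\sqrt2\,uu_x$ and $\sqrt2\,u_x=1-u^2+\sqrt2\,\xi$, so \eqref{ode} is just the equation for $u$. Next, $\xi_t=w_x+\sqrt2\,uw$. Integrating by parts and using \eqref{ode},
$$\frac d{dt}\int\xi^2=-2\int(\xi_x-\sqrt2\,u\xi)\,w=2\int m^2w_tw=k'(t).$$
Since $\xi=0$ for $t=\ell$, this proves \eqref{first}. Finally, the equation for $w$ gives
$$\tfrac12k''=\int m^2w_t^2+\int\big(w_x^2+(3u^2-1)w^2\big),$$
and the last integral equals $\int(w_x+\sqrt2\,uw)^2+\sqrt2\int\xi w^2$.
\end{proof}

\begin{Prop}\label{unif}
Let $\delta>0$ be smaller than an absolute constant, and let $u$ be a solution of \eqref{dir} with $\max k=\delta^2$. Then Lemma \ref{front} applies with $\eta=C\delta$, and on $S$ we have
\begin{equation}\label{bounds}
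|\xi|\le C\delta,\qquad \lr x\,w\le C\delta\,e^{-|z|/4},\qquad \tfrac12\delta^2\le k(t)\le\delta^2 .
\end{equation}
\end{Prop}

\begin{proof}
\step1{Uniform bounds}
By \eqref{dw}, $w(x',t)\ge e^{-C_0}w(x,t)$ for $|x'-x|\le1$. Since $\int_{x-1}^{x+1}m^2\ge\frac12\lr x^2$, the bound $k\le\delta^2$ gives
\begin{equation}\label{w1}
\lr x\,w\le C\delta,\qquad m^2|w_t|\le C_0\,mw\le C\delta .
\end{equation}
By \eqref{first}, $\int\xi^2dx\le\delta^2$. So every interval of length one contains a point where $|\xi|\le\delta$. From \eqref{ode}, \eqref{w1} and Gronwall's inequality we get $|\xi|\le C\delta$. Thus Lemma \ref{front} applies.

\step2{Decay of $w$}
Extend $u$, $w$ and $a$ by even reflection, as in Remark \ref{refl}. Item (iii) of Lemma \ref{front} remains true for the extended $a$, since the folding map $\R\to[-\ell,\ell]$ is $1$-Lipschitz. Let $R:=|z(P_0)|\ge36$ and $\rho:=R+|x_0|$. On $Q(P_0;R/2,\rho)$ we have $m\le\rho$ and $|z|\ge R/4\ge9$. Hence $|u|\ge\frac9{10}$ and $\G_\mu w\ge w$ there. By \eqref{w1}, on the same box $w\le C\delta(1+R)/\lr{x_0}$. Lemma \ref{decay} gives
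$$\lr{x_0}\,w(P_0)\le C\delta(1+R)e^{-R/2}\le C\delta e^{-R/4}.$$
For $R\le36$ this bound is contained in \eqref{w1}.

\step3{The lower bound for $k$}
By \eqref{first} we have $k(t)\ge k(\ell)=k(-\ell)$, so it is enough to show that $k(\ell)\ge\delta^2/2$. This is clear if $k$ attains its maximum at $\pm\ell$. Otherwise it does so at an interior point $t^*$, where $k''\le0$. In the rest of the proof all quantities are evaluated at $t=t^*$.

Since $\lr a\le\lr x\lr z$ and $m\le\lr a\lr z$, Step 2 and \eqref{dw} give
$$\int w^2\le\frac{C\delta^2}{\lr a^2},\qquad\int m^6w_t^2\le C_0^2\int m^4w^2\le C\delta^2\lr a^2 .$$
From \eqref{second} and $|\xi|\le C\delta$ we obtain $\int m^2w_t^2\le C\delta^3/\lr a^2$. By the Cauchy--Schwarz inequality,
$$\int m^4w_t^2\le C\delta^{5/2}.$$
On the other hand, by \eqref{ode},
$$\int m^4w_t^2=\int(\xi_x-\sqrt2\,u\xi)^2=\int\Big(\xi_x^2+\big(1+u^2+\sqrt2\,\xi\big)\xi^2\Big)\ge\frac12\int\xi^2 .$$
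So \eqref{first} yields $k(\ell)\ge\delta^2-C\delta^{5/2}\ge\delta^2/2$.
\end{proof}

\begin{corollario}\label{entire}
For every sufficiently small $\delta>0$ there is a smooth solution $u:\R^2\to(-1,1)$ of
$$u_{xx}+x^2u_{tt}+u-u^3=0$$
such that $u(-x,-t)=-u(x,t)$ and $w>0$. It satisfies the hypotheses of Lemma \ref{front} with $\eta=C\delta$, as well as \eqref{dw}, \eqref{ode} and \eqref{bounds} with $m=|x|$. Furthermore, $a$ is smooth and odd, and
\begin{equation}\label{speed}
c\,\delta\le\lr a\,a'\le C\delta .
\end{equation}
\end{corollario}

\begin{proof}
For each $\ell$ let $u_\ell$ be a solution of \eqref{dir} with $\max k=\delta^2$. The functions $a_\ell$ are uniformly Lipschitz, and $a_\ell(0)=0$ by symmetry. By \eqref{dw}, \eqref{ode} and \eqref{bounds}, the functions
$$\partial_xu_\ell,\quad\partial_x^2u_\ell,\quad w_\ell,\quad\partial_xw_\ell,\quad x\,\partial_tw_\ell$$
are uniformly bounded. The last two bounds give $|w_\ell(x,t)-w_\ell(x,t')|\le C(r+|t-t'|/r)$ for all $r>0$, so the $w_\ell$ are equicontinuous. Along a sequence $\ell\to\infty$, we conclude that $u_\ell\to u$ in $C^1_{\rm loc}(\R^2)$ and $a_\ell\to a$ locally uniformly.

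The limit solves the equation in the sense of distributions, and so it is smooth. The first two bounds in \eqref{bounds} pass to the limit. The third does too, by dominated convergence. Inequality \eqref{dw} follows from Lemma \ref{harn} with $\mu=0$. The same lemma applies to $1\pm u$. A non-negative function with $|\nabla f|\le C_0f$ is either positive or identically zero. Since $k>0$, we get $w>0$ and $|u|<1$.

It remains to prove the lower bound in \eqref{speed}. By \eqref{bounds} there is an absolute constant $L$ such that $\int_{\{|z|\le L\}}x^2w^2dx\ge\delta^2/4$ for every $t$. By \eqref{dw}, this integral is at most $C\lr a^2w(-a,t)^2$. Now use (i) and (ii) of Lemma \ref{front}.
\end{proof}

\section{Horizontal monotonicity}\label{s:mono}

In this section $u$ is the solution given by Corollary \ref{entire}, $\mu=0$ and $\G:=\G_0$. So far we know that $u_x>0$ only near the interface. By symmetry it is enough to study the region $\{z\ge0\}$. We set
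$$\psi:=1-u,\qquad\text{so that}\qquad\G\psi=u(1+u)\,\psi .$$
By Lemma \ref{harn},
\begin{equation}\label{dpsi}
|\nabla\log\psi|\le C_0;\qquad\text{in particular,}\qquad|x|\,w\le C_0\,\psi .
\end{equation}
Our aim is to replace $C_0$, in the last inequality, by an arbitrarily small constant.

\begin{no}
Given a point $P_0=(x_0,t_0)$, we write $R:=z(P_0)$, $a_0:=a(t_0)$ and $\rho:=R+|x_0|$. We denote by $R_0$ a sufficiently large absolute constant. We let $\theta=C\sqrt\delta\le\frac18$ be the constant in (iii) of Lemma \ref{front}. Thus $|a(t)-a_0|\le\theta R$ whenever $|t-t_0|\le16R\rho$.
\end{no}

\begin{lemma}\label{rate}
On $\{z\ge0\}$ we have $\big|\log\psi+\sqrt2\,z\big|\le C\big(\sqrt\delta\,z+1\big)$.
\end{lemma}

\begin{proof}
For $0\le z\le R_0$ this follows from \eqref{dpsi}, since $\psi=1$ where $z=0$. So let $R\ge R_0$. On the box $Q:=Q(P_0;4R,4\rho)$, where $|x|\le4\rho$, consider the solutions
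$$g_\pm:=g\big(x+a_0\pm(\theta R+9)\big).$$
On $Q$ we have $g_-\le g(z-9)$ and $g_+\ge g(z+9)$. By (i) of Lemma \ref{front}, it follows that $g_+>\frac9{10}$ where $u\ge\frac9{10}$, and that $g_-\le0$ where $u=\frac9{10}$.

Let $f$ be equal to $(u-g_+)^+$ on $\{u\ge\frac9{10}\}$ and to zero elsewhere. Then $f$ is continuous on $Q$ and $f\le1$. Where $f>0$, both $u$ and $g_+$ exceed $\frac9{10}$, so
$$\G f=(u^2+ug_++g_+^2-1)f\ge f .$$
The same holds with $(g_--u)^+$ in place of $(u-g_+)^+$. By Lemma \ref{decay},
$$g_--4e^{-4R}\le u\le g_++4e^{-4R}\qquad\text{at }P_0 .$$
Now $e^{-\sqrt2s}\le1-g(s)\le2e^{-\sqrt2s}$ for $s\ge0$, and $\sqrt2(1+\theta)<4$. For $R\ge R_0$ we deduce that
$$\tfrac12\,e^{-\sqrt2(R+\theta R+9)}\le\psi(P_0)\le6\,e^{-\sqrt2(R-\theta R-9)}.\qedhere$$
\end{proof}

The Grushin operator degenerates on the axis $\{x=0\}$. We treat the points close to it separately.

\begin{lemma}\label{axis}
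If $R\ge R_0$ and $|x_0|\le R/8$, then $w(P_0)\le C\psi(P_0)/R$.
\end{lemma}

\begin{proof}
Let $D:=\{|x|\le R/4,\ |t-t_0|\le R^2\}$. Since $a_0\ge7R/8$, on $D$ we have $z\ge R/2\ge9$, and so $\psi\le\frac1{10}$. With $\LL=\G+1-3u^2$, we compute on $D$
$$\LL\psi=(1+2u)\psi^2\le3\psi^2,\qquad
\LL\big(\psi^{3/2}\big)\ge\Big(\tfrac32u(1+u)+1-3u^2\Big)\psi^{3/2}\ge\psi^{3/2}.$$
Hence $\tilde\psi:=\psi-\psi^{3/2}$ satisfies $\LL\tilde\psi\le0$ and $\psi/2\le\tilde\psi\le\psi$. The function $f:=w-8C_0\tilde\psi/R$ then satisfies $\LL f\ge0$, so that $\G f\ge f$ where $f>0$. Moreover $f\le w\le1$, and $f\le0$ for $|x|=R/4$ by \eqref{dpsi}.

Extend $f^+$ by zero for $|x|\ge R/4$ and apply Lemma \ref{decay} on $Q(P_0;4R,R/4)$. We obtain $f(P_0)\le4e^{-4R}$. By Lemma \ref{rate}, this is at most $\psi(P_0)/R$.
\end{proof}

Away from the axis we use the sign of the Jacobi field once more, applying the maximum principle to its logarithm in the manner of Cheng and Yau \cite{CY}.

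\begin{lemma}\label{bern}
Let $0<\kappa\le\frac18$. If $R\ge\max\{R_0,2/\kappa\}$ and $|x_0|\ge\kappa R$, then
$$|x_0|\,w(P_0)\le C\,\kappa^{-1/2}\Big(\sqrt\delta+\frac1R\Big)^{1/2}\psi(P_0).$$
\end{lemma}

\begin{proof}
Set $r:=\kappa R/2\ge1$ and
$$\chi:=1-\frac{(x-x_0)^2}{r^2}-\frac{(t-t_0)^2}{r^2x_0^2}.$$
On $\{\chi\ge0\}$ we have $\frac12|x_0|\le|x|\le\frac32|x_0|$ and $R/2\le z\le2R$. Consider there the functions
$$h:=\log\psi+\sqrt2\,(x+a_0),\qquad \beta:=\frac w\psi=-h_t>0 .$$
By Lemma \ref{rate}, we have $\psi\le C/r$ and $|h|\le M$, where $M:=C(\sqrt\delta R+1)\ge4$.

Let $\mathcal A:=\G+2\nabla\log\psi\cdot\nabla$. The equations for $\psi$ and $w$ give
\begin{align*}
\mathcal Ah&=|\nabla h|^2+u(1+u)-2\ \ge\ |\nabla h|^2-3\psi,\\
\mathcal A\log\beta&=-(1+2u)\psi-|\nabla\log\beta|^2\ \ge\ -3\psi-|\nabla\log\beta|^2 .
\end{align*}
By \eqref{dpsi} we also have $|\nabla\chi|+|\mathcal A\chi|\le C/r$.

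The function $\Phi:=\log\beta+h/M+\log\chi$ attains its maximum on $\{\chi>0\}$ at some point $P_1$. There $\nabla\log\beta=-\nabla h/M-\nabla\chi/\chi$, and therefore
$$0\ge\mathcal A\Phi\ge\Big(\frac1M-\frac2{M^2}\Big)|\nabla h|^2-4\psi-3\frac{|\nabla\chi|^2}{\chi^2}+\frac{\mathcal A\chi}\chi
\ge\frac{|\nabla h|^2}{2M}-\frac C{r\chi^2}.$$
Since $|\nabla h|\ge|x|\beta\ge\frac12|x_0|\beta$, we find $|x_0|\,(\chi\beta)(P_1)\le C\sqrt{M/r}$. Finally, $\Phi(P_0)\le\Phi(P_1)$ and $|h|\le M$ imply $\beta(P_0)\le e^2(\chi\beta)(P_1)$.
\end{proof}

\begin{Prop}\label{mono}
For every $\varepsilon>0$, if $\delta$ is sufficiently small, then $\phi:=g^{-1}(u)$ satisfies
$$|\phi_x-1|+|x\phi_t|\le\varepsilon\qquad\text{on }\R^2 .$$
\end{Prop}

\begin{proof}
\step1{Smallness of $xw$}
Let $\kappa\le\frac18$ and $R_1\ge\max\{R_0,2/\kappa\}$. On $\{z\ge R_1\}$, Lemmata \ref{axis} and \ref{bern} give
$$\frac{|x|w}\psi\le C\kappa+C\kappa^{-1/2}\Big(\sqrt\delta+\frac1{R_1}\Big)^{1/2}.$$
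On $\{0\le z\le R_1\}$, \eqref{bounds} and \eqref{dpsi} give $|x|w/\psi\le C\delta e^{C_0R_1}$. Given $\varepsilon'>0$, we choose first $\kappa$, then $R_1$, and then $\delta$, so that both bounds are at most $\varepsilon'$. Using the symmetry of $u$ and \eqref{dw}, we obtain on the whole plane
\begin{equation}\label{small}
|x|\,w\le\varepsilon'(1-u^2),\qquad x^2|w_t|\le C_0\,\varepsilon'(1-u^2).
\end{equation}

\step2{Positivity of $u_x$}
Fix $t$ and suppose that $C_0\varepsilon'\le\frac12$. The set $\{x:u(x,t)\ge\frac9{10}\}$ is a half-line, unbounded to the right. On it, by \eqref{small},
$$u_{xx}=-u(1-u^2)-x^2w_t<0 .$$
A bounded, strictly concave function on such a half-line has positive derivative. So $u_x>0$ there and, by symmetry, where $u\le-\frac9{10}$. At the remaining points $u_x\ge\frac1{10}$.

\step3{Conclusion}
Let $z\ge0$. Since $\xi$ is bounded, integrating \eqref{ode} gives
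$$\xi(x,t)=\int_x^\infty\exp\Big(-\sqrt2\int_x^su(s',t)\,ds'\Big)\,s^2w_t(s,t)\,ds .$$
For $s\ge x$ we have $u(s,t)\ge u(x,t)\ge0$ by Step 2, and $u(s,t)\ge\frac9{10}$ for $s\ge x+9$. Hence \eqref{small} implies $|\xi|\le C\varepsilon'(1-u^2)$. By symmetry, this holds everywhere. It remains to observe that
$$\phi_x-1=\frac{\sqrt2\,\xi}{1-u^2},\qquad x\phi_t=\frac{\sqrt2\,xw}{1-u^2},$$
and to take $\varepsilon'$ small.
\end{proof}

\section{One-dimensional symmetry}\label{s:sym}

\begin{proof}[Proof of Theorem \ref{main}]
Let $u$ be given by Corollary \ref{entire}, with $\delta$ as in Proposition \ref{mono}, and regard it as a function on $\He^1$. It solves \eqref{AC}. Since $X\phi=\phi_x$ and $Y\phi=x\phi_t$, we have (i). Integrating \eqref{speed} gives
$$c\,\delta|t|\le|a(t)|+\tfrac12a(t)^2\le C\delta|t| ,$$
which proves (iii). Since $\phi=0$ where $z=0$, item (i) yields $|\phi-z|\le\varepsilon|z|$. As $a(t)\to\pm\infty$ for $t\to\pm\infty$, it follows that $u\to\pm1$ for $t\to\pm\infty$. We know that $Tu=w>0$, so Proposition \ref{minim} gives (ii). The last assertion follows from Remark \ref{planes}.
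\end{proof}

\begin{oss}
The limits of $u$ as $x\to\pm\infty$ are uniform in $y$ and locally uniform in $t$. So the uniformity in the theorem of Birindelli and Prajapat \cite{BP} cannot be dropped. Note also that the level sets of $u$ are smooth and non-characteristic, while at large scales the zero set is trapped between two of the cones of \cite{MSV}. The diffuse interface thus smooths out the singular line that keeps those cones outside the scope of the Bernstein theorem.
\end{oss}

For $n\ge2$ the field $T$ is also the bracket of $X_2$ and $Y_2$, which are almost tangent to flat level sets. This allows us to control $\varpi$ by its own gradient. The device of estimating powers of a vertical derivative through a bracket comes from the regularity theory of quasilinear subelliptic equations; see \cite{MZZ}.

\begin{proof}[Proof of Theorem \ref{rigid}]
Here $C$ depends on $n$. Let $v=X_1u=g'(\phi)X_1\phi$ and $\varpi=Tu/v=T\phi/X_1\phi$, as in Lemma \ref{jac}. Set $q:=2n+2$. Fix a smooth compactly supported function $\chi_1\ge0$ which equals $1$ near the origin, and let $\chi:=\chi_1(x/R,y/R,t/R^2)$. Define
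$$I:=\int v^2\varpi^{q-4}|\nH\varpi|^2\chi^q,\qquad J:=\int v^2\varpi^q\chi^q,\qquad N:=\int v^2|\nH\chi|^q .$$
Since $0<v\le1$, the integral of $v^2$ along each line in the direction $x_1$ is at most $2$. Hence $N\le CR^{-q}R^{2n+1}=C/R$.

Multiplying \eqref{burg} by $\varpi^{q-3}\chi^q$, integrating by parts and using H\"older's inequality, we get
\begin{equation}\label{cacc}
I\le I^{\frac12}J^{\frac12}+C\,I^{\frac12}J^{\frac12-\frac1q}N^{\frac1q}+C\,J^{1-\frac1q}N^{\frac1q}.
\end{equation}
Next consider the horizontal field
$$Z:=\sum_{j=2}^n\big((X_j\phi)\,Y_j-(Y_j\phi)\,X_j\big).$$
It satisfies $|Z|\le\frac1{10}$, $Z\phi=0$ and $\dH Z=-(n-1)T\phi$. Therefore
$$(n-1)\int g'(\phi)^2\,X_1\phi\;\varpi^q\chi^q=\int g'(\phi)^2\,Z\big(\varpi^{q-1}\chi^q\big).$$
We have $\frac9{10}\le X_1\phi\le\frac{11}{10}$ and $\frac{q-1}{n-1}\le5$. Since $5\cdot\frac{11}{10}\cdot\frac1{10}\cdot\big(\frac{10}9\big)^2<\frac7{10}$, it follows that
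\begin{equation}\label{hardy}
J\le\tfrac7{10}\,I^{\frac12}J^{\frac12}+C\,J^{1-\frac1q}N^{\frac1q}.
\end{equation}

Suppose that $\varpi\not\equiv0$. Then $J$ is bounded away from zero as $R\to\infty$, so $N/J\to0$. Dividing by $J$, we obtain $(I/J)^{1/2}\le1+o(1)$ from \eqref{cacc} and $1\le\frac7{10}(I/J)^{1/2}+o(1)$ from \eqref{hardy}. This is a contradiction.

Hence $Tu=0$, and $u$ solves the Euclidean Allen--Cahn equation in $\R^{2n}$. It tends to $\pm1$ as $x_1\to\pm\infty$, and it satisfies $\partial_{x_1}u>0$ and $|Du|\le C\,\partial_{x_1}u$, where $Du$ is the Euclidean gradient. By a theorem of Barlow, Bass and Gui \cite{BBG}, in any dimension a solution with values in $(-1,1)$ and with these three properties is one-dimensional.
\end{proof}

\subsection{Examples}\label{s:ex}
Corollary \ref{entire} and Proposition \ref{mono} show that the Grushin plane carries solutions which are strictly monotone in the \emph{horizontal} variable and are not one-dimensional. Theorem \ref{main} also lifts to many other groups.

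\begin{corollario}
Let $\mathbb G$ be a Carnot group, with any scalar product on its first layer. Suppose that there is a surjective homomorphism $\pi:\mathbb G\to\He^1$ which maps the first layer onto the first layer. Then \eqref{AC} has a solution $\mathbb G\to(-1,1)$ which is strictly monotone along a left invariant horizontal field and is not one-dimensional.
\end{corollario}

\begin{proof}
Choose an orthonormal basis $Z_1,\dots,Z_h$ of the first layer such that $Z_3,\dots,Z_h$ span the kernel of $\pi_*$ in that layer. After composing $\pi$ with an automorphism of $\He^1$, we may assume that $\pi_*Z_1=X$ and $\pi_*Z_2=Y$. If $u$ is as in Theorem \ref{main}, then $u\circ\pi$ solves \eqref{AC} and $Z_1(u\circ\pi)>0$. Since $\pi$ is linear in exponential coordinates, the level sets of $u\circ\pi$ are not hyperplanes.
\end{proof}

This applies to every non-abelian Carnot group of rank two, such as the Engel group, to every non-abelian free Carnot group, and to the products $\He^1\times\R^j$.

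\end{document}
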